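\documentclass[12pt]{article}
\usepackage{times,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\def\p{\partial}
\def\na{\nabla}
\def\ve{\varepsilon}
\def\la{\lambda}
\def\si{\sigma}
\def\th{\theta}
\def\R{\mathbb R}
\def\cD{\mathcal D}
\def\cL{\mathcal L}
\def\cU{\mathcal U}
\def\cN{\mathcal N}
\def\cQ{\mathcal Q}
\def\be{\mathbf e}
\def\dv{\operatorname{div}}
\def\curl{\operatorname{curl}}
\newcommand{\head}[1]{\bigskip\begin{center}\bf #1\end{center}}
\newcommand{\stm}[2]{\medskip{\bf #1.} {\it #2}\medskip}
\newcommand{\pf}{{\bf Proof.} }
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}
\title{The blowup of small smooth solutions to the 2-D\\
full compressible Euler system of Chaplygin gases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}\medskip

Small radial perturbations of a constant state give global smooth solutions of
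the 2-D full Euler system of Chaplygin gases, by a theorem of Ding, Witt and Yin.
Majda's conjecture on totally linearly degenerate systems predicts that, even
without symmetry, a smooth solution persists unless the solution itself blows up.
We disprove this conjecture in two space dimensions. For every $s$ we construct
smooth compactly supported perturbations, arbitrarily small in $H^s$, for which
the vorticity and the entropy gradient blow up in finite time, while density,
velocity and entropy stay uniformly close to the constant state. The singularity
is produced by an infinite sequence of localized Rayleigh--Taylor waves inside a
slow vortex.

\head{\S1. Introduction and main results}

We study the breakdown of small smooth solutions to the 2-D full Euler system
\[
\left\{\begin{aligned}
&\p_t\rho+\dv(\rho u)=0,\\
&\p_tu+u\cdot\na u+\rho^{-1}\na P=0,\\
&\p_tS+u\cdot\na S=0,
\end{aligned}\right.\tag{1.1}
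\]
where $x\in\R^2$ and $\rho,u,P,S$ are the density, velocity, pressure and specific
entropy. The gas obeys the Chaplygin law
\[ P=P_0-\frac{A(S)}{\rho},\tag{1.2}\]
with a constant $P_0>0$ and a smooth function $A>0$. As in [7], we fix
$\bar\rho>0$ and $\bar S$ with $P(\bar\rho,\bar S)>0$ and $A'(\bar S)\ne0$. The
initial data are
\[ (\rho,u,S)(0,x)=(\bar\rho+\rho_0(x),\,u_0(x),\,\bar S+S_0(x)).\tag{1.3}\]

All characteristic fields of (1.1)--(1.2) are linearly degenerate. For such
systems in $d$ dimensions, Majda [13, p.~89] conjectured that data in $H^s$,
$s>d/2+1$, typically give global smooth solutions unless the solution itself blows
up. Our main result is the following.

\stm{Theorem 1.1}{Let $s\ge0$. For every sufficiently small $\ve>0$ there is
$(\rho_0,u_0,S_0)\in C_0^\infty(\R^2)$ with
$\|(\rho_0,u_0,S_0)\|_{H^s}\le\ve$ such that the smooth solution of
(1.1)--(1.3) has a finite lifespan $T_*\le\ve^{-7}$, and

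(1) $|(\rho-\bar\rho,u,S-\bar S)|\le\ve$ on $[0,T_*)\times\R^2$, and
$\sup_{t<T_*}\|(\rho,u,S)(t)\|_{C^\alpha}<\infty$ for every $\alpha\in(0,1)$;

(2) $\displaystyle\limsup_{t\to T_*}\|\curl u(t)\|_{L^\infty}
=\limsup_{t\to T_*}\|\na S(t)\|_{L^\infty}=\infty$.}

\stm{Remark 1.1}{Small compactly supported data give global solutions in the
irrotational isentropic case (Alinhac [1]). With variable entropy this was proved
by Godin [9] for 3-D spherical flows and by Ding, Witt and Yin [7] for 2-D radial
flows. Hou and Yin allowed swirl [10], and then variable entropy and noncompact
support as well [11]; for lifespan bounds without symmetry see [12]. Theorem 1.1
shows that there is no global existence theorem for general data which are small
in $H^s$, however large $s$ is. Since the solution stays near the constant state,
it also disproves Majda's conjecture for $d=2$.}

\stm{Remark 1.2}{The closest earlier result is the counterexample of Gao, Lu, Tao
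and Yin [8] for $d=3$. It concerns isentropic Chaplygin gases, with data small in
the same sense as here, and relies on vortex stretching. That mechanism is absent
in the plane, where we use the baroclinic production of vorticity instead. The 2-D
isentropic case, stated as open in [8, Remark 1.6], is not settled here.}

\stm{Remark 1.3}{The support of our data grows as $\ve\to0$. Thus we do not decide
whether global existence holds for nonsymmetric data which are small and supported
in a fixed ball, as in [7], or small in weighted norms, as in [11]. We do not claim
that the exponent $7$ is optimal or that the blowup is generic.}

We now describe the proof and its sources. Starting from a steady stratified
vortex, we add infinitely many localized oscillations, each amplified by its
predecessors. This strategy is due to C\'ordoba and Mart\'inez-Zoroa [6].
Rayleigh--Taylor versions of it, with an external force, appear in [5] and [2], the
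latter with a shooting argument. From the unforced 3-D Euler blowup of OpenAI [15]
and of Alp\"oge, Buckmaster and Coiculescu [3] we take two ideas. The mean
corrections are found from a two-point problem in time, which is coercive under an
upper bound for the pressure Hessian (compare Brenier [4]); and this bound is
preserved by a wave profile whose derivative is almost nonnegative. The splitting
into mean and oscillating corrections also follows these papers, and Gevrey norms
are used for a similar purpose in [8]. The preprint [16] announces blowup for the
2-D inhomogeneous incompressible Euler equations. We have not had access to its
text, and its amplification mechanism may overlap with ours.

Three points need separate arguments in our setting. First, a Rayleigh--Taylor
wave creates a strong shear, which suppresses the next wave except near times when
the shear is stationary, and we have no force with which to steer it. We therefore
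add the waves in pairs, and tune the first so that the shear of the second has an
almost degenerate stationary point. Second, sound waves destroy the coercivity of
the two-point problem. We combine it with a forward hyperbolic problem on a much
older background. Third, to obtain small data we need all estimates to be uniform
in the Mach number and in the size of the vortex.

In \S2 we introduce the vortex and the induction hypotheses. In \S3 we invert the
linearized system approximately, and in \S4 we add one wave. The waves are chosen
in \S5. In \S6 we pass to an exact solution and prove Theorem 1.1. Apart from
standard analysis we use only the local theory of symmetric hyperbolic systems
[13, Chapter 2]: existence, finite propagation speed, and persistence of smoothness
as long as the solution is bounded in $C^1$ and stays in a compact set of
admissible states.

The following conventions are used throughout:

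$(\na X)_{ij}=\p_jX_i$, \ $a\otimes b=ab^T$, \ $a\times b=a_1b_2-a_2b_1$, \
and $e_1,e_2$ is the standard basis;

inequalities between matrices refer to their quadratic forms;

$\chi$ is a fixed radial function of Gevrey class $3/2$, on $\R$ or $\R^2$, with
$0\le\chi\le1$, $\chi=1$ for $|x|\le1/2$ and $\chi=0$ for $|x|\ge1$;

$C$ denotes absolute constants, also in exponents, and $C_s$ may depend on $s$.

\head{\S2. The background vortex and some preliminaries}

Let $\bar c=A(\bar S)^{1/2}/\bar\rho$ and $c>0$. Put $\rho=\bar\rho m/\tau$ and
$A(S)=A(\bar S)m$, and measure velocity in units $\bar c/c$ and time in units
$c/\bar c$. For $m$ near $1$, (1.1)--(1.2) is then equivalent to
\[ D_t\tau=\tau\dv u,\qquad mD_tu=c^2\tau\na\tau,\qquad D_tm=0,
\qquad D_t=\p_t+u\cdot\na.\tag{2.1}\]

We shall fix large integers $B$ and then $M$, and finally take $\delta>0$ small.
The constants $C$ do not depend on them. For $j\ge0$ and $n\ge-1$ set
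\[
\begin{gathered}
\delta_j=\delta^{2^j},\quad K_n=\delta^{-B^{n+2}},\quad
\ell_n=\exp\big(-\delta^{-2^{n/2}/20}\big),\quad
k_n=\exp\big(\delta^{-2^{n/2+1/4}/20}\big),\\
R=\ell_1^{-1},\qquad c=R^3,\qquad n^\flat=\lfloor\max(n,0)/M^2\rfloor-1.
\end{gathered}\tag{2.2}
\]
For each fixed exponent $L$ we have
\[ K_n^L\le\min(k_{n^\flat},\ell_n^{-1}),\qquad \ell_n^{-L}\le k_n,\qquad
k_n^L\le\ell_{n+1}^{-1},\qquad k_{n+2}^L\le e^{K_n}.\tag{2.3}\]
These hold for all $n$ if $\delta$ is small, and for all large $n$ if $\delta$ is
fixed. We use them without further comment.

For $p=2,\infty$ define the Gevrey norms
\[ [f]_{p,n}=\sum_{i,\alpha}\frac{K_n^{-i}k_n^{-2|\alpha|}}{(i!\,\alpha!)^2}
\sup_t\|\p_t^i\p_y^\alpha f(t)\|_{L^p},\]
and call $K_n^{-1}$, $k_n^{-2}$ their radii. Norms of this form have three
properties, whatever the radii. They satisfy $[fg]_p\le[f]_\infty[g]_p$. A
derivative costs $Ch^{-2}$ divided by the corresponding radius, if that radius is
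multiplied by $1-h$. Multiplying all radii by $h<1$ multiplies every term with
$(i,\alpha)\ne0$ by at most $h$. By the last property and Fa\`a di Bruno's formula,
if $f\ge K^{-C}$ and $[f]_\infty\le K^C$, then $f^{-1}$ and $f^{\pm1/2}$ have norm
at most $K^{C'}$ once the radii are divided by $K^{C'}$.

Let $x_*=Re_2$ and $\omega(r)=\chi(r/4R)$. With $r=|y-x_*|$, put
\[ m_0(y)=1+R^{-1}(R-r)\chi(R-r),\qquad
\tau_0^2(y)=1+2c^{-2}\int_r^\infty m_0\,\omega^2r'\,dr'.\]
Thus $m_0(0)=1$ and $\na m_0(0)=e_2/R$. To a map $X(t,y)$ we associate
\[
\begin{gathered}
F=\na X,\qquad J=\det F,\qquad a=m_0X_{tt},\qquad H=-(\na a)F^{-1},\\
E=F^Ta-\tfrac12c^2\na(\tau_0^2J^2).
\end{gathered}
\]
If $X(t,\cdot)$ is a diffeomorphism, then
\[ (\tau,u,m)=(\tau_0J,X_t,m_0)\circ X^{-1}\tag{2.4}\]
satisfies the first and third equations of (2.1), and the second with residual
$(F^{-T}E)\circ X^{-1}$. When $E=0$, $H$ is the Hessian of $-c^2\tau^2/2$. It
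plays the role of the pressure Hessian.

Let $X_{-1}(t,y)$ be the rotation of $y$ about $x_*$ by the angle $t\omega(r)$.
Then $J=1$ and $E=0$; this is a steady vortex. For $|t|\le1$ the functions $F$,
$\na a$, $a/R$, $m_0^{\pm1}$ and $\tau_0^{\pm2}$ have $L^\infty$ Gevrey norm at
most $C$ with both radii equal to $1$, uniformly in $R$.

We shall construct times $0=t_0<t_1<\cdots$, with $t_j+\delta_j^2$ decreasing, and
maps $X_n=X_{n-1}+\zeta_n$, $n\ge0$, defined for $t$ in
\[ I_n=\big[\,t_{\lfloor n/M\rfloor}-2/K_n,\
t_{\lfloor n/2\rfloor}+\delta_{\lfloor n/2\rfloor}^2\,\big].\]
Put $I_{-1}=[-2/K_{-1},\delta^2]$. The intervals decrease, and
$|I_n|\le2\delta_{\lfloor n/M\rfloor}^2$ for $n\ge0$. The induction hypotheses
are, for $0\le l\le5$ and $p=2,\infty$,
\begin{gather*}
[F_n]_{\infty,n}+[\na a_n]_{\infty,n}+[a_n/c]_{\infty,n}\le K_n,\qquad
[E_n]_{2,n}\le k_{n+1}^{-3},\tag{2.5}\\
[\p_t^l\zeta_n]_{p,n}+c\,[\p_t^l(J_n-J_{n-1})]_{p,n}\le k_n^{-1/2},\qquad
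[\p_t^l\na\zeta_n]_{2,n}\le\ell_n^{1/2},\tag{2.6}\\
H_n\le H_{n-1}+\ell_n^{1/4}.\tag{2.7}
\end{gather*}
Note that (2.5) holds for $n=-1$. The hypotheses imply $H_n\le C$, $|a_n|\le CR$
and $[\p_t^l(J_n-1)]_{\infty,n}\le1/c$. Since $X_n-y$ is bounded and $J_n$ is
close to $1$, each $X_n(t,\cdot)$ is a diffeomorphism.

To perturb a map $X$ we use the unknown $U=(Z,\pi)$, where $Z$ is a vector and
$\pi$ a scalar. Put
\[ \zeta=J^{-1}FZ,\qquad \varpi=\frac{\pi-a\cdot\zeta}{c\,\tau_0^2J},\qquad
\cD Z=F^T(m_0\zeta_{tt}+H^T\zeta),\]
and define a linear map $\cL$ and a symmetric bilinear map $\cQ$ by
\[
\begin{aligned}
\cL U&=\big(\cD Z+\na\pi,\ \dv Z+c^{-1}\varpi\big),\\
\cQ(U,U)&=\big(m_0(\na\zeta)^T\zeta_{tt}-\tfrac12\na(\tau_0^2\varpi^2),\
\det\na\zeta\big).
\end{aligned}\tag{2.8}
\]

\stm{Lemma 2.1}{If $(f,g)=(E,0)+\cL U+\cQ(U,U)$, then $X_+=X+\zeta$ satisfies
\[ J_+=J-c^{-1}\varpi+g,\qquad
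E_+=f-\tfrac12c^2\na\big(\tau_0^2g(2J_+-g)\big).\]}

\pf Piola's identity gives $J_+=J+\dv Z+\det\na\zeta$, which is the first formula.
Hence
\[ \tfrac12c^2\tau_0^2(J_+-g)^2=\tfrac12c^2\tau_0^2J^2-\pi+a\cdot\zeta
+\tfrac12\tau_0^2\varpi^2.\]
Insert this in
$E_+=(F+\na\zeta)^T(a+m_0\zeta_{tt})-\frac12c^2\na(\tau_0^2J_+^2)$. The terms
$(\na\zeta)^Ta$ cancel, and $-(\na a)^T\zeta=F^TH^T\zeta$.\epf

\head{\S3. An approximate right inverse of the linearized system}

In \S3 and \S4 we fix $n\ge-1$ and assume that $X_{-1},\dots,X_n$ have been
constructed. We write
\[ X=X_n,\qquad K=K_n,\qquad \ell=\ell_{n+1},\qquad k=k_{n+1},\qquad
\Theta=k_{n^\flat}^2.\]
Let $I=[t_-,t_+]$, with $t_-=\min I_n$ and $t_+=\max I_{n+1}$. For
$\la\in[1,2]$ put $I^\la=[t_-+(2-\la)/K,t_+]$ and
\[ \|f\|_{p,\la}=\sum_{i,\alpha}
\frac{\la^{i+|\alpha|}\ell^{|\alpha|}}{(i!\,\alpha!)^2}
\sup_{t\in I^\la}r(t)^i\|\p_t^i\p^\alpha f(t)\|_{L^p},\qquad
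r(t)=K^{-B_0}e^{-(t-t_-)/|I|}.\tag{3.1}\]
Here $B_0\ge4$ is an absolute constant, fixed below. We omit $\la$, and omit $p$
when $p=2$. We write $\|f\|^t$ for the part of the sum with $\alpha=0$, and
$\|f\|^y$ for the part with $i=0$. The notation $\|f\|\prec\|g\|$ means
\[ \|f\|_{\la-CK^{-2}}\le K^C\|g\|_\la\qquad(3/2\le\la\le2).\]
For example, $\|f_t\|\prec\|f\|$, $\|\na f\|\prec\ell^{-1}\|f\|$ and
$\|f\|_\infty\prec\ell^{-C}\|f\|$. Whenever a term is absorbed, the argument is
applied first to finite partial sums.

We have $\cD Z=GZ_{tt}+G_1Z_t+G_0Z$ and $\varpi=\beta_0\pi/c-\beta_1\cdot Z$, where
$G=m_0J^{-1}F^TF\ge K^{-C}$ and $\beta_0\ge1/2$. By (2.5), each of these five
coefficients $b$ satisfies
\[ \|b\|_\infty\le K^C,\qquad
\text{the terms of $\|b\|_\infty$ with $(i,\alpha)\ne0$ have sum at most
$K^{C-B_0}$}.\tag{3.2}\]
The exponents $C$ in (3.2), in (3.4), and in the corresponding bounds in the proof
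of Lemma 4.1 do not depend on $B_0$. We fix $B_0$ large compared with them.

Let $\Lambda=(c^{-2}-\Delta)^{1/2}$, and set
\[ \|U\|=\|Z\|+\|\Lambda\pi\|,\qquad \|(f,g)\|_*=\|f\|+\|\Lambda^{-1}g\|.\]
Then $\|\cL U\|_*\prec\|U\|$, with no loss of spatial derivatives. The same holds
for the parts $\|\cdot\|^t$.

\stm{Lemma 3.1}{For each $\la$ there is a linear map $(f,g)\mapsto U$ such that
\[ \|U\|\prec\|(f,g)\|_*,\qquad
\|\cL U-(f,g)\|_*\prec\Theta^{-1}\|(f,g)\|_*.\]}

\pf Normalize $\|(f,g)\|_*=1$.

{\it Step 1. A two-point problem.} Let
$\mathcal H=\{(Z,\psi)\in L^2:\dv Z+c^{-1}\psi=0\}$. Its orthogonal complement
consists of the fields $(\na\pi,-\pi/c)$, whose norm is $\|\Lambda\pi\|_{L^2}$.
The orthogonal projection $\mathbb P$ onto $\mathcal H$ is a Fourier multiplier.
Put $\mathbf D(Z,\psi)=(\cD Z,\psi_{tt})$,
$Y^0=(-\na\Lambda^{-2}g,c^{-1}\Lambda^{-2}g)$ and $h=(f,0)-\mathbf DY^0$. Then
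$\|Y^0\|+\|h\|\prec1$. We solve
\[ \mathbb P\mathbf DY=\mathbb Ph,\qquad Y\in H_0^1(I^\la;\mathcal H).\tag{3.3}\]
If $Z$ vanishes at both ends of $I^\la$, then
\[ -\iint Z\cdot\cD Z=\iint\big(m_0J|\zeta_t|^2+m_0J_t\,\zeta\cdot\zeta_t
-J\zeta\cdot H\zeta\big)\ge\frac12\iint|\zeta_t|^2\ge K^{-C}\iint|Z_t|^2.\]
Here we used $H\le C$, $|J_t|\le1$, $|I|\le2\delta^2$ and Poincar\'e's inequality.
By the Lax--Milgram lemma, (3.3) has a unique solution. The operator
$\mathbb P\operatorname{diag}(G,1)$ has an inverse on $\mathcal H$ of norm at most
$K^C$. So the equation also bounds $Y_{tt}$, and
\[ \sup_t\sum_{l\le2}\|\p_t^lY\|_{L^2}\le K^C\sup_t\|h\|_{L^2}.\tag{3.4}\]
Difference quotients show that $Y$ is smooth. Apply (3.4) to $\p_y^\alpha Y$, sum,
and absorb the commutators by (3.2). This gives
$\sum_{l\le2}\|\p_t^lY\|^y\le K^C\|h\|$. Next differentiate (3.3) in $(t,y)$ and
invert $\mathbb P\operatorname{diag}(G,1)$ at each time. Absorbing again, we get
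\[ \|Y_{tt}\|\le K^C(\|h\|+\|Y\|+\|Y_t\|).\]
Since $\|\p_t^lY\|\le\|\p_t^lY\|^y+2K^{-B_0}\|\p_t^{l+1}Y\|$, we conclude that
$\sum_{l\le2}\|\p_t^lY\|\prec1$.

Put $(Z,\psi)=Y^0+Y$. Then $\dv Z+\psi/c=g$, and
$(\cD Z-f,\psi_{tt})=-(\na\pi,-\pi/c)$ for some $\pi$. Hence $U^{\rm in}=(Z,\pi)$
satisfies
\[ \cL U^{\rm in}=(f,g)+(0,e/c),\qquad e=\varpi-\psi,\qquad
\|U^{\rm in}\|+\|e\|\prec1.\tag{3.5}\]

{\it Step 2. A forward problem on an old background.} Let $\cL^\flat$ be the
operator (2.8) for $X_{n^\flat}$. Put $K^\flat=K_{n^\flat}$ if $n^\flat\ge0$, and
$K^\flat=C$ if $n^\flat=-1$. The coefficients of $\cL^\flat$ have norm at most
$(K^\flat)^C$ with radii $1/(2K^\flat)$ and $1/\Theta$. If $n^\flat\ge0$, then
$\lfloor n/M\rfloor\ge M(n^\flat+1)$. So for large $M$ and small $\delta$ we have,
in all cases,
\[ (K^\flat)^C|I|\le1.\tag{3.6}\]

Consider $\cL^\flat U=(f',e'/c)$, where the sources and $U$ vanish near the left
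endpoint. Differentiate the second equation in $t$. Then
$\mathcal V=(Z,Z_t,\pi/c)$ solves a symmetric hyperbolic system
\[ A_0\mathcal V_t+c\,A(\na)\mathcal V+A_1\mathcal V=(0,f',e'_t),\]
where $A_0=\operatorname{diag}(1,G^\flat,\beta_0^\flat)$, the operator
$A(\na)\mathcal V=(0,\na\mathcal V_3,\dv\mathcal V_2)$ is skew-adjoint with
constant coefficients, and $A_1$ obeys the same bounds as the coefficients of
$\cL^\flat$. Let
$\mathcal E_i=\langle A_0\p_t^i\mathcal V,\p_t^i\mathcal V\rangle^{1/2}$ and
$r_i=(\la r(t))^i/i!^2$. We have
\[ \binom il r_i\le r_lr_{i-l},\qquad
\binom il r_i\le(i+1-l)\,r_{l-1}r_{i+1-l}\quad(l\ge1).\]
Thus the energy identity gives, with $\Gamma=(K^\flat)^C$,
\[ \frac d{dt}\sum_ir_i\mathcal E_i\le(\Gamma-|I|^{-1})\sum_ii\,r_i\mathcal E_i
+\Gamma\sum_ir_i\big(\mathcal E_i+\|\p_t^i(f',e'_t)\|_{L^2}\big).\]
By (3.6) the first term on the right is nonpositive, and Gronwall's inequality
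loses only a constant. Decreasing $\la$ by $K^{-2}$ lets us exchange the sum and
the supremum in $t$, at the cost $CK^2$. We recover $\na\pi$ from the first
equation and obtain
\[ \|U\|^t\prec\|f'\|^t+\|e'\|^t.\tag{3.7}\]

Let $\Pi_\Theta$ be the Fourier projection to frequencies at most $\Theta$. Let
$\chi_1(t)$ be a Gevrey cutoff which vanishes near the current left endpoint and
equals $1$ beyond distance $K^{-3}$ from it. Then $\|\chi_1\|_\infty\le C$. Define
$U^{\rm out}$ by $\cL^\flat U^{\rm out}=(0,-\chi_1\Pi_\Theta e/c)$. Its spatial
derivatives solve equations of the same form, and each spatial derivative of a
coefficient or of $\Pi_\Theta e$ costs $C\Theta$. We apply (3.7) three times,
decreasing the radius but keeping the interval, and find
\[ \|\p_y^\alpha U^{\rm out}\|^t\prec\Theta^{|\alpha|},\qquad|\alpha|\le2.\tag{3.8}\]
We now restrict to the interval where $\chi_1=1$.

{\it Step 3. The error.} Put $U=U^{\rm in}+\Pi_{\Theta^2}U^{\rm out}$. Since
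$\ell\Theta^2\le1$, we have $\|U\|\prec1$. By (3.5),
\[ \cL U-(f,g)=(0,(1-\Pi_\Theta)e/c)+\mathcal R,\qquad
\mathcal R=\cL\Pi_{\Theta^2}U^{\rm out}+(0,\Pi_\Theta e/c).\]
The first term has norm at most $\Theta^{-1}\|e\|$. In the terms of
$\|\mathcal R\|_*$ with $\alpha\ne0$, the spatial derivatives fall on coefficients
or on functions of frequency at most $\Theta^2$. Their sum is therefore
$\prec\ell(k_n^2+\Theta^2)\le\Theta^{-1}$. For the terms with $\alpha=0$ write
\[ \mathcal R=\cL(\Pi_{\Theta^2}-1)U^{\rm out}+(\cL-\cL^\flat)U^{\rm out}.\]
By (3.8) the first summand contributes $\prec\Theta^{-2}$. By (2.6) the
coefficients of $\cL-\cL^\flat$ have $L^2$-based norm at most
$K^C\ell_{n^\flat+1}^{1/2}\le\Theta^{-3}$. They multiply time derivatives of
$Z^{\rm out}$ and $\pi^{\rm out}/c$, whose $L^\infty$-based norms are
$\prec\Theta^2$ by (3.8) and $H^2\subset L^\infty$. Hence
$\|\mathcal R\|_*\prec\Theta^{-1}$.\epf

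\head{\S4. Addition of a localized wave}

Let $N=(\nu,1)$ and $\eta=(1,-\nu)$, where $|\nu|\le K$. Along the central
trajectory $y=0$ define
\[ v=Fe_1,\qquad w=FN,\qquad \gamma=R^{-1}X_{tt},\qquad \xi=F^{-T}\eta.\]
Primes denote time derivatives. We have $v\times w=J$ and
$\xi\cdot x=(x\times w)/J$ for every vector $x$. Since $\na m_0(0)=e_2/R$, we also
have $Hw=-w''-\gamma$. Therefore, for any function $z(t)$,
\[ (zw)''+Hzw=z''w+2z'w'-z\gamma.\tag{4.1}\]
This vector is orthogonal to $w$ exactly when
\[ (|w|^2z')'=(\gamma\cdot w)z.\tag{4.2}\]
Let $z$ solve (4.2) on $I$, and put $W=|z||w|$ and
$\Upsilon=\xi\cdot(2z'w'-z\gamma)$. We assume
\begin{gather*}
0<W(t')\le2W(t)\le2K\quad(t'\le t),\qquad |W'(t_-)|\le W(t_-),\tag{4.3}\\
\text{at each }t\in I,\quad\text{either }\Upsilon(t)\ge0
\text{ or }W(t)\le\ell.\tag{4.4}
\end{gather*}

Let $\varphi(\th)$ be the $2\pi$-periodic function of mean zero such that
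$\p_\th\varphi=(\chi(\th/\ell)-\bar\chi)/(1-\bar\chi)$ on $[-\pi,\pi]$, where
$\bar\chi$ is the mean of $\chi(\th/\ell)$. Put
$\Xi(y)=\chi(y/\ell)(\p_\th\varphi)(k\eta\cdot y)$. Then $\Xi(0)=1$ and
$-\ell\le\Xi\le1$.

\stm{Proposition 4.1}{Under (4.3)--(4.4) there is $X_{n+1}=X+\zeta$ on
$[t_-+1/K,t_+]\supset I_{n+1}$ which satisfies (2.5)--(2.7) with index $n+1$, and
\begin{align*}
|\p_t^l(\na\zeta-\Xi\,zw\otimes\eta)|&\le\ell^{1/2}\qquad(l\le3),\tag{4.5}\\
\|\p_t^l\zeta(t)\|_{H^s}&\le C_s\ell^{-C-s}\big(k^{-1}+k^{2s}W(t)\big)
\qquad(l\le2,\ s\in\mathbb N).\tag{4.6}
\end{align*}
If $z$ is multiplied by a constant, $\zeta$ depends continuously on that
constant.}

We shall work with functions of $(t,y,\th)$ which are periodic in $\th$. We write
$f=\bar f+\tilde f$, where $\bar f$ is the mean in $\th$. All oscillating parts
$\tilde f$ will be supported in $|y|\le\ell$. In (3.1), $\p^\alpha$ and $L^p$ now
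refer to $(y,\th)$. The norm $\|\cdot\|_{p,W}$ has the additional factor $1/W(t)$
inside the supremum, so that $\|f\|_p\le K\|f\|_{p,W}$.

Put $e=FN/|FN|$ and $V=|e_t|^2-m_0^{-1}e\cdot He$. If $\zeta=Ye$ with a scalar $Y$,
then $Z=JYN/|FN|$ and
\[ N\cdot\cD Z=m_0|FN|(Y_{tt}-VY).\tag{4.7}\]
In particular $Y_0=z|w|$ solves $Y_0''=V(t,0)Y_0$, and $V\ge-C$.

\stm{Lemma 4.1}{Let $h$ be supported in $|y|\le\ell$. The solution of
$Y_{tt}-VY=h$ with zero Cauchy data at the left end of $I^\la$ satisfies
$\|Y\|_{p,W}\le K^C\|h\|_{p,W}$. Moreover $\|Y_0\|_{\infty,W}\le K^C$.}

\pf The functions $e$, $V$ and $|FN|^{\pm1}$ satisfy (3.2). On $|y|\le\ell$ we have
$\|V-V(t,0)\|_\infty\le K^C\ell k_n^2\le\ell^{2/3}$, and the same holds for $e$,
$F$, $H$ and $m_0$. If $V$ is replaced by $V(t,0)$, the solution is
\[ W(t)\int^tW(t')^{-2}\int^{t'}W(t'')h(t'')\,dt''\,dt'.\]
By (4.3) its $L^p$ norm is at most $4W(t)\sup(\|h\|_{L^p}/W)$. Apply this to the
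derivatives in $(y,\th)$ and absorb $V-V(t,0)$. This bounds $\|Y\|_{p,W}^y$. The
equation and (4.3) then bound $\|Y_{tt}\|^y_{p,W}$ and $\|Y_t\|^y_{p,W}$. The higher
time derivatives follow as in Step 1 of Lemma 3.1. This last argument also applies
to $Y_0$, because $|Y_0|=W$ and $|Y_0'|\le K^CW$ by (4.3).\epf

{\bf Proof of Proposition 4.1.} {\it Step 1. The two-scale problem.} Replace $\na$
by $\na_y+k\eta\p_\th$ in (2.8). This gives operators $\cL_k$ and $\cQ_0+k\cQ_1$.
There is no $k^2$ term, since $\p_\th\zeta\otimes\eta$ has rank one. Put
\[ \mathcal F(U)=(E,0)+\cL_kU+(\cQ_0+k\cQ_1)(U,U).\]
We use three facts.

(a) The first component of $\cQ_1$ is parallel to $\eta$, hence orthogonal to $N$.

(b) Each term of $\cQ_1$ has a factor differentiated in $\th$. So the mean of
$\cQ_1(U,U')$ depends only on $\tilde U$ and $\tilde U'$.

(c) Since $\det\na\zeta=\p_1(\zeta_1\p_2\zeta_2)-\p_2(\zeta_1\p_1\zeta_2)$, the
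means of the second components of $\cQ_0$ and $\cQ_1$ are divergences in $y$, and
(b) also holds for the vector field in the second case.

We measure $\bar U$ as in \S3, put
$\|\tilde U\|_W=\|\tilde Z\|_W+\|\tilde\pi\|_W$, and measure residuals by
\[ \cN(f,g)=\|N\cdot\tilde f\|_W+k^{-1/3}\|(\bar f,\bar g)\|_*
+k^{-2/3}\|(\tilde f,\tilde g)\|_W.\]

{\it Step 2. The linear correction.} Given $(f,g)$ with $\cN(f,g)=\epsilon$, we
define $U'$ as follows. Its mean is given by Lemma 3.1, applied to
$(\bar f,\bar g)$. By (4.7) and Lemma 4.1 we find $Z^\parallel$, parallel to $N$,
with $N\cdot\cD Z^\parallel=N\cdot\tilde f$. Then $\tilde f-\cD Z^\parallel$ is a
multiple of $\eta$. We put
\[ \tilde\pi'=k^{-1}\p_\th^{-1}\big(e_1\cdot(\tilde f-\cD Z^\parallel)\big),\qquad
Z^\perp=k^{-1}(\p_\th^{-1}\tilde g)\,e_1,\qquad
\tilde Z'=Z^\parallel+Z^\perp,\]
where $\p_\th^{-1}$ is the primitive of mean zero. Thus
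$\|\tilde\pi'\|_W+\|Z^\perp\|_W\prec k^{-1/3}\epsilon$, and
\[ \|\tilde U'\|_W\prec\epsilon,\qquad\|\bar U'\|\prec k^{1/3}\epsilon.\tag{4.8}\]
The oscillating part of $\cL_kU'-(f,g)$ is
$(\cD Z^\perp+\na_y\tilde\pi',\ \dv_y\tilde Z'+\tilde\varpi'/c)$. Hence
\[ \cN(\cL_kU'-(f,g))\prec(\Theta^{-1}+\ell^{-1}k^{-1/3})\,\epsilon.\tag{4.9}\]

Suppose that $\|\bar U''\|+\|\tilde U''\|_W\le3k^{-5/6}$. The oscillating part of a
product always contains an oscillating factor, so it has the weight $W$ and the
required support. By (4.8) and (c),
$\cN(\cQ_0(U'',U'))\prec\ell^{-C}k^{-1/2}\epsilon$. By (a), $k\cQ_1(U'',U')$ does
not contribute to the first term of $\cN$. By (b) and (c), it contributes
$\prec\ell^{-C}k^{-1/3}\cdot k\cdot k^{-5/6}\epsilon$ to the second. It contributes
$\prec\ell^{-C}k^{-2/3}\cdot k\cdot k^{-5/6}\cdot k^{1/3}\epsilon$ to the third.
Altogether,
\[ \cN\big((\cQ_0+k\cQ_1)(U'',U')\big)\prec\ell^{-C}k^{-1/6}\epsilon.\tag{4.10}\]

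{\it Step 3. Iteration.} Let $Y$ solve $Y_{tt}=VY$ with the Cauchy data of
$\chi(y/\ell)Y_0$ at $t_-$. By Lemma 4.1,
\[ \|Y-\chi(y/\ell)Y_0\|_{\infty,W}\le K^C\ell^{2/3}.\tag{4.11}\]
Define $U^0$ by $\zeta^0=k^{-1}\varphi(\th)Ye$ and $\pi^0=0$. Then
$\|U^0\|_W\le K^Ck^{-1}$, $N\cdot\cD Z^0=0$ and $\eta\cdot Z^0=0$. Together with
(a), (c) and $\|E\|\le k^{-3}$, this gives
$\cN(\mathcal F(U^0))\prec\ell^{-C}k^{-4/3}$.

Given $U$, apply Step 2 to $(f,g)=\mathcal F(U)$ and replace $U$ by $U-U'$. The new
residual is
\[ \mathcal F(U)-\cL_kU'-(\cQ_0+k\cQ_1)(2U-U',U').\]
As long as the iterates have norm at most $k^{-5/6}$, (4.9), (4.10) and (2.3) show
that each step divides $\cN$ by at least $3$ and decreases $\la$ by at most
$CK^{-2}$. Summing (4.8), we see that the iterates satisfy
\[ \|\tilde U-U^0\|_W\le\ell^{-C}k^{-4/3},\qquad
\|\bar U\|\le\ell^{-C}k^{-1},\tag{4.12}\]
so the condition persists. We stop after $\lceil K\rceil$ steps. Then
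$\la\ge2-C/K$ and $\cN(\mathcal F(U))\le e^{-K}$. The linear operations do not
depend on the normalization of $z$, so $U$ is a polynomial in that normalization.

{\it Step 4. The new map.} Set $\th=k\eta\cdot y$. If $B$ is large, the chain rule
gives $[f|_{\th=k\eta\cdot y}]_{\infty,n+1}\le C\|f\|_{\infty,1}$. For oscillating
parts the $L^2$ norm gains a factor $\ell$ from the support. By (4.12),
\[ \na\zeta=(\p_\th\varphi)\,Ye\otimes\eta+O(\ell^{-C}k^{-1/3}),\]
in $[\cdot]_{p,n+1}$ and with five time derivatives. The main term has norm at most
$K^C$ for $p=\infty$ and $K^C\ell$ for $p=2$. Also $\zeta$, $\varpi$ and their first
five time derivatives have norm at most $\ell^{-C}k^{-1}$. By Lemma 2.1,
\[ [E_{n+1}]_{2,n+1}\le c^2k^Ce^{-K}\le k_{n+2}^{-3},\qquad
c\,[\p_t^l(J_{n+1}-J)]_{p,n+1}\le\ell^{-C}k^{-1}+ck^Ce^{-K}.\]
We fix $B\ge13$ so large that $K_{n+1}=K^B$ exceeds all the powers $K^C$ above.
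Then (2.5) and (2.6) hold with index $n+1$. The bounds (4.5) and (4.6) follow from
(4.11) and (4.12).

It remains to prove (2.7). By definition,
$(H_{n+1}-H)F_{n+1}=-\na(m_0\zeta_{tt})-H\na\zeta$. By (4.5) this equals
\[ -\Xi\,\big((zw)''+H(t,0)zw\big)\otimes\eta+O(K^C\ell^{1/2}).\]
By (4.1) and (4.2), the vector in parentheses is $\Upsilon\xi/|\xi|^2$. Since
$\xi\cdot w=0$, we have $F_{n+1}^T\xi=\eta+O(K^C\ell^{1/2})$ for $|y|\le\ell$.
Therefore
\[ H_{n+1}-H=-\Xi\,\Upsilon\,\frac{\xi\otimes\xi}{|\xi|^2}+O(K^C\ell^{1/2}).\]
Now $|\Upsilon|\le K^CW$ and $-\ell\le\Xi\le1$. So (4.4) gives
$H_{n+1}\le H+\ell^{1/4}$.\epf

\head{\S5. Analysis along the central trajectory and choice of the waves}

For the vortex, $\gamma=(-\sin t,\cos t)$. By (2.6), for every $X_n$ both $\gamma$
and $J$ differ from their values for the vortex by $O(\delta)$ in $C^3$. Let
$\be_1(t),\be_2(t)$ be the positively oriented orthonormal frame with
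$\gamma=|\gamma|\be_2$. Given $j$ and $t_j$, we write $\phi=\delta_j$ and
\[ t=t_j+\phi^2\si,\qquad v=\phi^{-6}(v_1\be_1+\phi v_2\be_2),\qquad
w=\phi^5(w_1\be_1+\phi w_2\be_2).\tag{5.1}\]
Dots denote derivatives in $\si$. With $D^2=w_1^2+\phi^2w_2^2$ we have
\[ v_1w_2-v_2w_1=J,\qquad \p_\si(D^2\dot z)=|\gamma|w_2z,\tag{5.2}\]
the second equation being (4.2).

We use two operations. By (4.5), adding a wave with $z=\phi^{-11}\hat z$ leaves $w$
unchanged and replaces $(v_1,v_2)$ by $(v_1,v_2)+\hat z(w_1,w_2)$. For the waves
$2j+1$ and $2j+2$ the errors in this statement, including the change of frame, are
$O(\phi^{100})$ in $C^3$, and we shall not display them. Replacing $N$ by
$N-\phi^{11}\hat ae_1$ replaces $(w_1,w_2)$ by $(w_1,w_2)-\hat a(v_1,v_2)$. We
shall start from $\nu=-1/(2\delta)$ and always have $|\nu|\le1/\delta$.

We say that $(\mathrm P_j)$ holds if, for $X_{2j}$ and some $N$,
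\[ \|(v_1,v_2,w_1,w_2)-(1,-2,\si^2,1-2\si^2)\|_{C^3([0,1])}\le\delta^{1/2},\qquad
|w_1(0)|+|\dot w_1(0)|\le\phi.\]

\stm{Lemma 5.1}{There is $X_0$ satisfying (2.5)--(2.7) and $(\mathrm P_0)$.}

\pf For the vortex, $v=\be_1$, $w=\nu\be_1+\be_2$ and $\gamma=\be_2$. Take
$\nu=-1/(2\delta)$ and $z=\nu^{-1}\delta^{-6}\cosh(t/|N|)$. Then (4.2) and (4.3)
hold. Also $\Upsilon=\nu z-2|N|^2z'>0$, since $|N|^2|z'|\le|tz|$. Apply Proposition
4.1. Up to $O(\delta^{100})$ we obtain $v_1=\delta^6+\cosh(t/|N|)$ and
$v_2=-2\cosh(t/|N|)$, where $\cosh(t/|N|)=1+2\delta^6\si^2+O(\delta^8)$ in $C^3$.
Subtract from $w$ the multiple of $v$ which makes $w_1(0)=0$. Then
\[ w_1=\delta^{-5}\nu\big(1-v_1(\si)/v_1(0)\big)=\si^2+O(\delta^2)\]
in $C^3$, and $w_2$ is determined by (5.2).\epf

For every later wave we take $z$ with $W'(t_-)=W(t_-)>0$. This determines $z$ up to
a constant factor. The function $W'/W$ has derivative $V(t,0)-(W'/W)^2$, and
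$V\ge-C$ while $|I|\le2\delta^2$. Hence $W'/W\ge1/2$ on $I$. In particular $z$ has
no zero and $W$ increases. The function $\varrho=D^2\dot z/z$ satisfies
\[ \dot\varrho=|\gamma|w_2-\varrho^2/D^2,\qquad\varrho\ge-D\dot D.\tag{5.3}\]

\stm{Lemma 5.2}{Fix $\kappa>0$, and let $n\in\{2j,2j+1\}$. Let $t_+$ correspond to
$\si_1\le1$, and let $0\le\si_0\le\si_1-\kappa$. Assume that
$\|(w_1,w_2)\|_{C^2([\si_0,\si_1])}\le1/\kappa$ and
$|w_1(\si_0)|+|\dot w_1(\si_0)|\le\phi$. Assume also that $|\ddot w_1|\ge\kappa$
and $w_2\ge\kappa$ on $[\si_0,\si_0+\kappa]$, and that $|w_1|\ge\kappa^4$ on
$[\si_0+\kappa,\si_1]$. Put $h=\phi^{1/4}$. Then, for small $\delta$ and with
constants depending on $\kappa$,
\[ 0<\varrho(\si_0+h)\le Ch^2,\qquad
|\varrho|\le C\ \text{ on }[\si_0+h,\si_1].\tag{5.4}\]
If moreover $zw_1>0$ at $\si_1$ and $W(t_+)\le\phi^{-13}$, then (4.3) and (4.4)
hold, and
\[ W\le\exp(-\phi^{-1/5})\quad\text{for }\si\le\si_0+h.\tag{5.5}\]}

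\pf On $[\si_0+h/2,\si_0+2h]$ we have $h^2/C\le D\le Ch^2$ and $|\dot D|\le Ch$. By
(5.3), the function $\hat\varrho=\varrho/h^2$ satisfies there
\[ h^2\p_\si\hat\varrho=b_1-b_2\hat\varrho^2,\qquad 1/C\le b_1,b_2\le C,\qquad
\hat\varrho\ge-Ch.\]
The interval $[\si_0+h/2,\si_0+h]$ has length $1/(2h)$ in the variable $\si/h^2$.
Comparison with Riccati equations with constant coefficients gives
$1/C\le\hat\varrho\le C$ on $[\si_0+h,\si_0+2h]$. Now (5.4) follows from (5.3).

On the last interval $\dot z/z\ge1/(Ch^2)$. So $W$ grows across it by a factor at
least $C^{-1}e^{1/(Ch)}$, which proves (5.5). The monotonicity of $W$ gives (4.3).
Next, $\gamma\times w=-|\gamma|\phi^5w_1$ and $w'\times w=O(\phi^9)$. Therefore
\[ J\Upsilon=\phi^5z\big(|\gamma|w_1+O(\phi^2)\,\varrho/D^2\big).\]
For $\si\ge\si_0+h$ the function $w_1$ has a fixed sign and
$|w_1|\ge\phi^{1/2}/C$, while $\phi^2|\varrho|/D^2\le C\phi$. So $\Upsilon>0$
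there. For earlier times $W\le\ell$, by (5.5) and because
\[ k_{2j+2}\le\exp(\phi^{-1/8}).\tag{5.6}\]
This proves (4.4).\epf

The next lemma describes the limit of $(w_1,w_2)$ after the first wave of a pair.
For $0<\mu\le1/2$ put
\begin{gather*}
\mathsf a=\frac{\mu^2(1-\mu)}{1+\mu},\qquad
\mathsf b=\mathsf b(\mu)=\frac{2\mu^2e^{1/\mu}}{1+\mu},\qquad
z_*(\si)=\si^{-1}e^{-1/\si},\\
d_1(\si)=\si^2(1-\mathsf bz_*)-\mathsf a,\qquad
d_2(\si)=(1-2\si^2)(1-\mathsf bz_*)+2\mathsf a.
\end{gather*}

\stm{Lemma 5.3}{There are $0<\mu_1<\mu_2<1/2$ with the following properties for
$\mu\in[\mu_1,\mu_2]$.

(1) $d_1(\mu)=\dot d_1(\mu)=0$, $\ddot d_1(\mu)<0$, $d_2(\mu)>0$, and $d_1<0$ on
$(\mu,2^{-1/2}]$.

(2) $d_2$ has exactly two zeros in $[\mu,2^{-1/2}]$. They are interior and simple.
We call the larger one $\si^*(\mu)$.

(3) For $\mu=\mu_1$ we have $\int_\mu^{\si^*}d_2\,d\si<0$.

(4) For $\mu=\mu_2$ there is $\si'\in(\mu,\si^*)$ such that $d_2>0$ on
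$[\mu,\si']$, and the solution of $\dot\varrho=d_2-\varrho^2/d_1^2$ with
$\varrho(\si')=0$ exists up to $\si^*$ and is positive at $\si^*$.}

\pf Direct computation gives $d_1(\mu)=0$, $d_2(\mu)=\mathsf a/\mu^2$,
$d_2(2^{-1/2})=2\mathsf a$, and
\[ \dot d_1=2\si\Big(1-\frac{\mathsf b(\mu)}{\mathsf b(\si)}\Big),\qquad
\p_\si\log\mathsf b(\si)=\frac{\si^2+\si-1}{\si^2(1+\si)}.\]
Thus $\mathsf b(\cdot)$ decreases up to $(\sqrt5-1)/2$ and then increases. Also
$\mathsf b(2^{-1/2})<2.42<e^2/3=\mathsf b(1/2)$. This proves (1) for all
$\mu\le1/2$.

We have $d_2=2\mathsf a-(\mathsf bz_*-1)(1-2\si^2)$. On $(0,1)$ the function
$\log z_*$ is concave, and $x\mapsto\log(e^x-1)$ is concave and increasing. So the
product is strictly log-concave on the interval where both factors are positive.
Hence (2) holds whenever $d_2$ takes a negative value in $[\mu,2^{-1/2}]$.

As $\mu\to0$ we have $\mathsf b\to\infty$, so
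$\int_\mu^{2^{-1/2}}d_2\to-\infty$. Choose $\mu_1$ for which this integral is
negative. Then (3) holds, since $d_2>0$ to the right of $\si^*$.

For $\mu=1/2$ we have $\mathsf bz_*\le e/3<1$, so $d_2>0$. Let
$\mu_*\in(\mu_1,1/2)$ be the first value for which $d_2\ge0$ on
$[\mu,2^{-1/2}]$. For this value choose $\mu_*<\si'<\si''<2^{-1/2}$ with $d_2>0$ on
$[\mu_*,\si'']$. The solution in (4) is then positive on $(\si',2^{-1/2}]$. Take
$\mu_2<\mu_*$ close to $\mu_*$. By continuity, $d_2>0$ on $[\mu_2,\si'']$ and the
solution is positive on $[\si'',2^{-1/2}]$, which contains $\si^*(\mu_2)$.\epf

\stm{Proposition 5.1}{If $(\mathrm P_j)$ holds, then there are $t_{j+1}$,
$X_{2j+1}$ and $X_{2j+2}$ satisfying (2.5)--(2.7) and $(\mathrm P_{j+1})$. Put
$t_j'=t_j+\delta_j^{9/4}$. Then $t_j'<t_{j+1}$, and for $n\in\{2j+1,2j+2\}$
\[ \|\p_t^l\zeta_n(t)\|_{H^s}\le k_n^{-1/2}\qquad
(t\le t_j',\ l\le2),\tag{5.7}\]
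provided that $\delta$ is small or $j$ is large, depending on $s$.}

\pf Below, $o(1)$ refers to $\delta\to0$, uniformly in $j$ and in
$\mu\in[\mu_1,\mu_2]$.

{\it Step 1. The first wave.} Lemma 5.2 applies with $\si_0=0$ and $\si_1=1$. The
limit of (5.3) is
\[ \dot\varrho=1-2\si^2-\varrho^2/\si^4,\]
and it has the solution $\varrho_*=\si^2-\si^3=\si^4\dot z_*/z_*$. By (5.4), every
subsequential limit $\varrho$ on $(0,1]$ is a bounded solution of this equation. It
is nonnegative near $0$, because a solution of (5.3) stays positive while $w_2>0$.
Now
\[ \p_\si(\varrho-\varrho_*)=-\si^{-4}(\varrho+\varrho_*)(\varrho-\varrho_*),
\qquad\int_0\si^{-4}\varrho_*\,d\si=\infty.\]
So boundedness forces $\varrho=\varrho_*$. Normalize
$\hat z(1)=(\mathsf b/\mathsf a)z_*(1)$. Then
$\hat z=(\mathsf b/\mathsf a)z_*+o(1)$ in $C^3([\mu_1/2,1])$. Proposition 4.1 gives
a map $X_{2j+1}$, depending continuously on $\mu$, for which
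\[ (v_1,v_2)=(1,-2)+(\mathsf b/\mathsf a)z_*\,(\si^2,1-2\si^2)+o(1).\]
Thus $w_1/v_1=\mathsf a+d_1/v_1+o(1)$. By Lemma 5.3(1), this quotient has a
nondegenerate local maximum at a point $\si_0=\mu+o(1)$, with value
$\hat a=\mathsf a+o(1)$. Replace $w$ by $w-\phi^{11}\hat av$. Then
\[ (w_1,w_2)=(d_1,d_2)+o(1)\ \text{ in }C^3([\mu_1/2,1]),\qquad
w_1(\si_0)=\dot w_1(\si_0)=0.\]

{\it Step 2. The choice of $\mu$.} By Lemma 5.3(2) there is a unique point
$\si_*=\si^*(\mu)+o(1)$ at which
\[ w_2=-2\phi w_1.\tag{5.8}\]
Put $t_{j+1}=t_j+\phi^2\si_*$. Lemma 5.2 applies to the second wave, with
$\si_1=\si_*+\phi^2$ and an absolute constant $\kappa$. The number
$\varrho(\si_*)$ depends continuously on $\mu$. For $\mu=\mu_1$, (5.3), (5.4) and
Lemma 5.3(3) give
\[ \varrho(\si_*)\le Ch^2+\int_{\si_0+h}^{\si_*}|\gamma|w_2\,d\si<0.\]
For $\mu=\mu_2$ we have $\varrho(\si')>0$. By comparison with the solution of (5.3)
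which vanishes at $\si'$, Lemma 5.3(4) gives $\varrho(\si_*)>0$. We can therefore
fix $\mu$ so that $\dot z(\si_*)=0$.

{\it Step 3. The second wave.} Normalize $\hat z=\phi^{-6}\mathsf z$ by
$\mathsf z(\si_*)w_1(\si_*)=1$. Near $\si_*$, $\mathsf z$ is bounded in $C^3$, and
$W(t_+)\le C\phi^{-12}$. Proposition 4.1 gives $X_{2j+2}$. We express the new $v$
and $w$ in the variables (5.1) with index $j+1$, marked by $+$. Thus
$\phi_+=\phi^2$ and $\si=\si_*+\phi^2\si_+$. By (5.8),
\[ v_1^+=\mathsf zw_1+\phi^6v_1=1+O(\phi^2),\qquad
v_2^+=\phi^{-1}(\mathsf zw_2+\phi^6v_2)=-2+O(\phi).\]
These estimates and those below hold in $C^3$ for $\si_+\in[0,1]$. Subtract from $w$
the multiple of the new $v$ which makes $w_1^+(0)=0$. Then
\[ w_1^+=\phi^{-5}v_1^+\big(\mathsf r(\si)-\mathsf r(\si_*)\big),\qquad
\mathsf r=\frac{w_1}{v_1^+}=\frac1{\mathsf z+\phi^6v_1/w_1}.\]
Here $\mathsf r$ is bounded in $C^3$ as a function of $\si$, and
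$\dot{\mathsf r}(\si_*)=O(\phi^6)$. By (5.2) and (5.8), at $\si_*$ we have
\[ \ddot{\mathsf r}=-\frac{|\gamma|w_2}{D^2\mathsf z}+O(\phi^6)
=2\phi\,(1+O(\delta)).\]
Hence $w_1^+=\si_+^2+O(\delta)$, and its derivative at $\si_+=0$ is $O(\phi^3)$.
Finally
\[ w_2^+=(J+v_2^+w_1^+)/v_1^+=1-2\si_+^2+O(\delta).\]
This proves $(\mathrm P_{j+1})$. In the course of the proof $\nu$ has changed by
$O(\phi^{11})$, and $t_{j+1}+\delta_{j+1}^2<t_j+\delta_j^2$ because
$\si_*<2^{-1/2}$. The estimate (5.7) follows from (4.6), (5.5) and (5.6).\epf

Lemma 5.1 and Proposition 5.1 complete the induction. Put
$T=\lim t_j\le\delta^2$.

\head{\S6. Uniform energy estimates and proof of Theorem 1.1}

With $q=c(1-\tau^2)/2$ and $\mathfrak s=R(m-1)$, the system (2.1) for
$\cU=(q,u,\mathfrak s)$ becomes the symmetrizable hyperbolic system
\[ D_tq+c\tau^2\dv u=0,\qquad mD_tu+c\na q=0,\qquad D_t\mathfrak s=0.\tag{6.1}\]
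We need a stability estimate in which $c$ does not enter the exponential. The
commutation argument below is that of M\'etivier and Schochet [14].

\stm{Lemma 6.1}{Let $s\ge4$ be even. On a time interval of length at most $1$, let
$\cU_a\in C^1(H^\infty)$ solve (6.1) with a right side $f$ in the second equation.
Assume that $|q_a|/c+|\mathfrak s_a|/R\le1/10$, and that for some $\Gamma\ge1$
\[ |\na u_a|+|\na\mathfrak s_a|+cR^{-1}|\na q_a|\le\Gamma,\qquad
c+\Gamma+\|\cU_a\|_{W^{s+1,\infty}}\le\Gamma_1.\]
Prescribe $H^\infty$ data for $\cU$ at the right endpoint $t^*$, and put
$\epsilon=\|(\cU-\cU_a)(t^*)\|_{H^s}+\sup_t\|f\|_{H^s}$. There is $C_s$ such that,
if $\epsilon\le(\Gamma_1e^\Gamma)^{-C_s-1}$, the solution of (6.1) exists on the
whole interval and
\[ \|\cU-\cU_a\|_{H^s}\le(\Gamma_1e^\Gamma)^{C_s}\epsilon.\]}

\pf Write $\hat\cU=(\hat q,\hat u,\hat{\mathfrak s})=\cU-\cU_a$, and assume
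$\|\hat\cU\|_{H^s}\le1$. Then $\tau^2$ and $m$ lie in $[1/2,2]$. With $D_t$ the
material derivative of the exact solution,
\[
\begin{aligned}
D_t\hat q+c\tau^2\dv\hat u&=-\hat u\cdot\na q_a+2\hat q\dv u_a,\\
D_t\hat u+cm^{-1}\na\hat q&=-\hat u\cdot\na u_a
+\frac{\hat{\mathfrak s}}{mm_a}\frac cR\na q_a-\frac f{m_a},\\
D_t\hat{\mathfrak s}&=-\hat u\cdot\na\mathfrak s_a.
\end{aligned}\tag{6.2}
\]
The coefficients of $\hat\cU$ on the right are $O(\Gamma)$. The operator
$\mathcal A(\hat q,\hat u)=(\tau^2\dv\hat u,m^{-1}\na\hat q)$ is skew-adjoint for
the norm
$\|\hat\cU\|_0^2=\int(\tau^{-2}\hat q^2+m|\hat u|^2+\hat{\mathfrak s}^2)$. Since
$D_t\tau=\tau\dv u$ and $D_tm=0$, the weights have material derivatives
$O(\Gamma)$, and $[D_t,\mathcal A]$ is a first order operator with coefficients
$O(\Gamma)$. In particular
$|\frac d{dt}\|\hat\cU\|_0|\le C\Gamma\|\hat\cU\|_0+C\|f\|_{L^2}$.

Apply $\mathcal A^s$ to the first two equations; it commutes with $c\mathcal A$.
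Apply $\na^{s-1}\curl(m\,\cdot)$ to the second equation; this removes the term
$cm^{-1}\na\hat q$. Apply $\na^s$ to the third. We obtain equations for
$\mathcal A^s(\hat q,\hat u)$, $\na^{s-1}\curl(m\hat u)$ and
$\na^s\hat{\mathfrak s}$, with principal parts $D_t+c\mathcal A$, $D_t$ and $D_t$.
By the Leibniz rule and the Sobolev inequalities, their sources are bounded in $L^2$
by
\[ C_s\Gamma\|\na^s\hat\cU\|_{L^2}
+\Gamma_1^{C_s}\big(\|\hat\cU\|_{H^{s-1}}+\|f\|_{H^s}\big).\]
The leading part of $\mathcal A^s(\hat q,\hat u)$ is
$(\tau^2/m)^{s/2}(\Delta^{s/2}\hat q,\Delta^{s/2-1}\na\dv\hat u)$. Define
\[ \mathcal E=\|\mathcal A^s(\hat q,\hat u)\|_0+\|\na^{s-1}\curl(m\hat u)\|_{L^2}
+\|\na^s\hat{\mathfrak s}\|_{L^2}+\Gamma_1^{C_s'}\|\hat\cU\|_0.\]
For large $C'_s$, the div-curl estimate and interpolation show that $\mathcal E$ is
equivalent to $\|\na^s\hat\cU\|_{L^2}+\Gamma_1^{C'_s}\|\hat\cU\|_{L^2}$, with
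constants depending only on $s$, and that it controls
$\Gamma_1^{C_s}\|\hat\cU\|_{H^{s-1}}$. Hence
\[ |\mathcal E'|\le C_s\Gamma\mathcal E+\Gamma_1^{C''_s}\|f\|_{H^s}.\]
Gronwall's inequality and a continuity argument finish the proof.\epf

{\bf Proof of Theorem 1.1.} We may assume that $s\ge4$ is even.

{\it Step 1. An exact solution.} Let $\cU_n$ be the field associated with $X_n$ by
(2.4). Put $n_j=M(j+1)-1$ and $\mathsf k_j=k_{n_j}$. Then $I_{n_j}$ and $I_{2j+2}$
contain $[t_j,t_{j+1}]$, and we apply Lemma 6.1 on this interval with
$\cU_a=\cU_{n_j}$.

By (5.7), the waves with $2j+2<n\le n_j$ change $F$ and $F_t$ by at most $1$ on
$[t_j,t_{j+1}]$. In Lagrangian variables,
\[ \na u_a=F_tF^{-1},\qquad \na\mathfrak s_a=F^{-T}R\na m_0,\qquad
c\na q_a=F^{-T}E-a.\tag{6.3}\]
So we can take $\Gamma=K_{2j+2}^4$. We fix $M$ so large that, besides (3.6), we
have $4B^{2j+4}\le2^{n_j/2}/20$ for all $j$. Then $e^\Gamma\le\mathsf k_j$. By (2.5)
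and $c\le k_1$ we can take $\Gamma_1=\mathsf k_j^{C_s}$, and
$\|f\|_{H^s}\le\mathsf k_j^{C_s}k_{n_j+1}^{-3}$.

At time $t_{j+1}$, (5.7) applies to every wave with $n>n_j$. Differentiating (2.4)
along the segment from $X_{n_j}$ to $X_{n_{j+1}}$, which consists of
diffeomorphisms, we get
\[ \|(\cU_{n_{j+1}}-\cU_{n_j})(t_{j+1})\|_{H^s}
\le\mathsf k_j^{C_s}k_{n_j+1}^{-1/2}.\]
Let $\cU^{(L)}$ solve (6.1) backward from the data $\cU_{n_L}(t_{L+1})$. By Lemma
6.1, (2.3) and downward induction on $j$, it exists on $[0,t_{L+1}]$, and for
$j\le L$
\[ \|\cU^{(L)}-\cU_{n_j}\|_{H^s}\le k_{n_j+1}^{-1/4}\quad
\text{on }[t_j,t_{j+1}].\tag{6.4}\]
With $\delta$ fixed, the same argument gives (6.4) in any higher Sobolev norm for
all sufficiently large $j$. By the Arzel\`a--Ascoli theorem, a subsequence converges
locally in $C^1$ to a solution $\cU$ on $[0,T)\times\R^2$ with the same bounds. Thus
$\cU(t)\in H^\infty$ in the sense that each Sobolev norm is finite for $t$ near $T$.
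By persistence of regularity, $\cU\in C^\infty([0,T);H^\infty)$.

{\it Step 2. Size of the solution.} By (2.6) and (6.4),
\[ |\tau-1|+|m-1|+|u|/c\le C/R\quad\text{on }[0,T)\times\R^2.\tag{6.5}\]
By (2.5) and (6.3), $\cU_n$ has Lipschitz constant at most $K_n^C$ on $I_n$. By
(2.6), $|\cU_n-\cU_{n-1}|\le K_n^Ck_n^{-1/2}$. Interpolation shows that these
differences are summable in $C^\alpha$ for every $\alpha<1$. With (6.4), this bounds
$\cU(t)$ in $C^\alpha$ uniformly for $t<T$.

At $t=0$ we have $X_{-1}=y$ and
\[ \|m_0-1\|_{H^s}\le C_sR^{-1/2},\qquad\|\tau_0-1\|_{H^s}\le C_sR^3c^{-2},\qquad
\|\p_tX_{-1}\|_{H^s}\le C_sR^2.\]
Use (2.6) for $\zeta_0$ and $J_0$, and (5.7) for the later waves. At $t=0$, the
derivatives of $X_{n_0}$ and of its inverse of orders $1$ to $s+1$ are then at most
$k_0^{C_s}$, and $\|J_{n_0}-1\|_{H^s}\le k_0^{C_s}/c$. Together with (6.4) this
gives
\[ \|(\tau-1,u/c,m-1)(0)\|_{H^s}\le k_0^{C_s}R^{-1/2}.\tag{6.6}\]

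{\it Step 3. Blowup.} At time $t_j'$, (5.7) applies to all waves with $n>2j$. By
(6.4), the value of $\na\cU$ at $X_{n_j}(t_j',0)$ therefore differs by $O(1)$ from
the value of $\na\cU_{2j}$ at $X_{2j}(t_j',0)$. We compute the latter from
$(\mathrm P_j)$, with $\si=\phi^{1/4}$. First,
\[ |\na\mathfrak s|=|F^{-T}e_2|=|v|/J\ge\tfrac12\phi^{-6}.\]
Second, $(\na u)v=v'$ and $(\na u)w=w'$, so
\[ J\,|\curl u|=|w\cdot v'-v\cdot w'|
=\phi^{-3}|w_1\dot v_1-v_1\dot w_1|+O(\phi^{-1})\ge\phi^{-11/4}.\]
Both quantities tend to infinity as $j\to\infty$, and the points
$X_{n_j}(t_j',0)$ stay in a bounded set.

{\it Step 4. Compact support.} Let $\cU'$ solve (6.1) with data
$\chi(x/L)(1-\chi(4x/L))\,\cU(0)$. These data tend to $0$ in $H^s$ as
$L\to\infty$. So for large $L$ the solution $\cU'$ is smooth on $[0,T]$ and as small
as we wish. The data of $\cU$ and $\cU'$ agree for $L/4\le|x|\le L/2$, and the
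characteristic speeds of both solutions are at most $2c$. Hence, for large $L$, the
two solutions agree near $|x|=L/3$ for all $t<T$. We use $\cU$ for $|x|\le L/3$ and
$\cU'$ for $|x|\ge L/3$. The result is a smooth solution on $[0,T)$ with the
compactly supported data $\chi(x/L)\,\cU(0)$, and Steps 2 and 3 remain valid for it.

Finally, given a small $\ve$, choose $\delta$ so that $R^{-3/7}=\ve$, and return to
the variables of (1.1). By (6.6) and $k_0^{C_s}R^{-1/2}=o(R^{-3/7})$, the initial
perturbation has $H^s$ norm at most $\ve$. Assertion (1) follows from Step 2.
Assertion (2) follows from Step 3 and $A'(\bar S)\ne0$. The lifespan is
$T_*=cT/\bar c\le R^3=\ve^{-7}$.\epf

\end{document}
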